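\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kr}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\cyc}{\mathfrak{S}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Or}{\mathrm{O}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}
\title{Almost flat metric connections with antisymmetric torsion}
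\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C20; Secondary 53C05, 53C23}
\keywords{almost flat manifolds, skew-symmetric torsion, collapsing}

\begin{abstract}
We prove a common generalization of the Cartan--Schouten theorem and the
Gromov--Ruh theorem on almost flat manifolds. If a closed manifold carries a
metric connection with antisymmetric torsion whose curvature is small
relative to the diameter, then it is diffeomorphic to $(N\times S)/A$. Here
$N$ is a nilmanifold, $S$ is a product of compact simple Lie groups and
$7$-spheres, and $A$ is a finite extension of a torus. No bound on the
torsion is assumed, and a quantitative form of the statement has a converse.
The torus is essential: there are examples with non-zero rational Pontryagin
class. We also show that bounds on the curvature of the connection and on the
diameter imply the existence of a Riemannian metric with bounded sectional
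curvature and diameter.
\end{abstract}
\maketitle

\section{Introduction}\noindent
Let $(M^n,g)$ be a closed, connected Riemannian manifold. Every $3$-form
$T(X,Y,Z)=\la T(X,Y),Z\ra$ is the torsion of exactly one metric connection,
\[
\nabla_XY\ =\ \nabla^g_XY+\tfrac12\,T(X,Y).
\]
The Bismut connection of a Hermitian manifold and the characteristic
connections of $G_2$ and $\mathrm{Spin}(7)$ geometry are of this form, see
\cite{Ag}. Denote by $\kr$ the curvature of $\nabla$. We call $(g,T)$
\emph{$\varepsilon$-flat} if
\[
\|\kr\|_\infty\cdot\diam(M,g)^2\ \le\ \varepsilon .
\]
This condition is scale invariant, and it contains no hypothesis on $T$, $dT$
or $\nabla T$. We shall determine the manifolds on which it can hold with
small $\varepsilon$.

Two classical theorems treat the extreme cases. For $\kr=0$, \'E.~Cartan and
J.\,A.~Schouten showed in 1926 that the universal covering is a product of a
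Euclidean space, compact simple Lie groups and round $7$-spheres \cite{CS}.
Their result was proved again by Wolf \cite{Wo} and, without the
classification of symmetric spaces, by Agricola and Friedrich \cite{AF}.
Later classification results, such as \cite{WYZ}, \cite{CMS}, \cite{MS},
likewise start from an exact equation, $\kr=0$ or $\nabla T=0$. For $T=0$,
Gromov \cite{Gr} and Ruh \cite{Ru} proved that an $\varepsilon(n)$-flat
manifold is an infranilmanifold. One is therefore led to ask whether
nilmanifolds, compact Lie groups and $S^7$ account for all almost flat
connections with antisymmetric torsion.

The closest earlier results control the torsion by assumption. Ghanaat
\cite{Gh} obtained the conclusion of Gromov and Ruh for any metric connection
with $(\|\kr\|_\infty+\|T\|_\infty^2)\diam^2\le\varepsilon(n)$, a hypothesis
that excludes the compact simple groups and $S^7$. Min-Oo and Ruh \cite{MR1}
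proved comparison theorems for structures that are pointwise close to a given
compact semisimple model. In our situation no model is given. The torsion and
the Riemannian curvature may be arbitrarily large, and large at several
different scales, as on a product of small spheres $S^3$ and $S^7$ of
unrelated radii. The Riemannian curvature does turn out to be almost
non-negative. By Kapovitch, Petrunin and Tuschmann \cite{KPT}, a finite
covering then fibres over a nilmanifold with simply connected fibre, but
their theory does not identify the fibre.

\medskip\noindent
The main result of this paper, Theorem~\ref{main}, is that an
$\varepsilon(n)$-flat manifold is diffeomorphic to a quotient
\[
(N\times S)/A,
\]
where $N$ is a nilmanifold, $S$ is a product of compact simple Lie groups and
$7$-spheres, and $A$ is a finite extension of a torus acting by automorphisms
of both factors. In particular, a simply connected $\varepsilon(n)$-flat
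manifold is diffeomorphic to one of the spaces of Cartan and Schouten. The
theorem includes estimates under which the converse holds, and so
characterizes the manifolds that are $\varepsilon$-flat for all $\varepsilon$
(Theorem~\ref{iff}). One might expect that $A$ can be taken finite, but this
is false (Theorem~\ref{example}). On the way we prove that a bound on
$\|\kr\|_\infty\diam^2$ yields a Riemannian metric with bounded sectional
curvature and diameter, as well as a sharp a priori estimate for the torsion
(Theorem~\ref{bounded}).

The starting point is the observation of \cite{AF} that the torsion of a flat
connection is parallel for the connection with torsion $T/3$. An approximate
version of this fact allows us to split $T$ according to its scales and to
enlarge each scale separately to unit size. Only after this step does the
collapsing theory of Cheeger, Fukaya and Gromov \cite{CFG} become applicable.
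Since we argue with sequences, the constants are not explicit.

\section{The case of bounded curvature}\noindent
We write $T_X$ for the skew-symmetric endomorphism $T(X,-)$ and $\cyc$ for
the cyclic sum over $X,Y,Z$. A dot denotes the action of an endomorphism on
tensors as a derivation. Let $D_X=\nabla_X-\frac13T_X$ be the metric
connection with torsion $T/3$, and put
\[
Q_T(X,Y)\ :=\ -\tfrac19\big([T_X,T_Y]+T_{T(X,Y)}\big).
\]
The tensor $\la Q_T(X,Y)Z,U\ra$ is a linear combination of terms
$\la T(\cdot,\cdot),T(\cdot,\cdot)\ra$ and is symmetric in the two pairs of
arguments. Directly from the definition,
\begin{equation}\label{Q}
\cyc Q_T(X,Y)Z=\tfrac19\,\cyc T(T(X,Y),Z),\qquad
\la Q_T(X,Y)Y,X\ra=\tfrac29\,|T(X,Y)|^2 .
\end{equation}
For $\kr=0$, the next statement is contained in \cite[Prop.~2.1]{AF}.

\begin{prop}\label{basic}
There is a constant $C=C(n)$ such that
\[
|DT|\le C|\kr|,\qquad |\kr^D-Q_T|\le C|\kr| .
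\]
Moreover, $\la\kr^g(X,Y)Y,X\ra=\la\kr(X,Y)Y,X\ra+\frac14|T(X,Y)|^2$.
\end{prop}
\begin{proof}
From $\nabla_X=D_X+\frac13T_X$ we get
\begin{equation}\label{RD}
\kr(X,Y)=\kr^D(X,Y)-Q_T(X,Y)+\tfrac13\big((D_XT)_Y-(D_YT)_X\big).
\end{equation}
The first Bianchi identity for $D$ reads
\[
\cyc\kr^D(X,Y)Z=\tfrac19\,\cyc T(T(X,Y),Z)+\tfrac13\,\cyc(D_XT)(Y,Z).
\]
By \eqref{Q}, the quadratic terms cancel in the cyclic sum of \eqref{RD}, and
\[
b(X,Y,Z,U):=\cyc\la\kr(X,Y)Z,U\ra=\cyc(D_XT)(Y,Z,U).
\]
Put $v(X,Y,Z,U)=(D_UT)(X,Y,Z)$ and let $\Alt$ be the projection onto
$4$-forms. The last equation says $b=v-4\Alt v$. Hence $v=b-\frac43\Alt b$.
This is the first estimate, and the second follows from \eqref{RD}. Finally,
$\nabla^g_X=D_X-\frac16T_X$ gives
\[
\kr^g(X,Y)=\kr^D(X,Y)-\tfrac16\big((D_XT)_Y-(D_YT)_X\big)
-\tfrac1{18}T_{T(X,Y)}+\tfrac1{36}[T_X,T_Y].
\]
The terms with $DT$ do not contribute to sectional curvatures, and the
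coefficient of $|T(X,Y)|^2$ is $\frac29+\frac1{18}-\frac1{36}=\frac14$.
\end{proof}

\begin{cor}\label{myers}
If $|\kr|\le1$, then $\Ric^g(X,X)\ge\frac14|T_X|^2-C(n)|X|^2$, and every
minimizing unit speed geodesic $\gamma$ of length $\ell$ satisfies
\[
\int_0^\ell|T_{\dot\gamma}|\,dt\ \le\ C(n)\,(1+\ell^2).
\]
\end{cor}
\begin{proof}
The first claim follows by taking a trace. By the second variation formula,
$\Ric^g(\dot\gamma,\dot\gamma)\le(n-1)\pi^2/\ell^2$ at some point of $\gamma$,
so $|T_{\dot\gamma}|\le C(1+1/\ell)$ there. Since
$D_{\dot\gamma}\dot\gamma=0$, the function $|T_{\dot\gamma}|$ is $C$-Lipschitz.
It is therefore at most $C(1+1/\ell+\ell)$ everywhere.
\end{proof}

\noindent
We use the Cartan--Schouten theorem in the form proved in
\cite[Prop.~2.2, Thm~2.2]{AF}. On a complete, simply connected manifold with
$\kr=0$, the torsion splits along the de Rham decomposition. Each
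non-Euclidean factor is either a compact simple Lie group, with $T$ a multiple
of the Lie bracket, or a round $S^7$, with $T$ pointwise a multiple of the
vector cross product. A product $S$ of such factors, with its flat connection,
will be called a \emph{Cartan--Schouten space}; a point is allowed. Note that
$\pi_1(S)=\pi_2(S)=0$. The group of isometries preserving the torsion is
denoted by $\Aut(S)$.

\begin{lem}\label{alg}
Let $\tau$ be a $3$-form on a Euclidean space $V$ such that $\tau_X\ne0$ for
$X\neq0$ and $Q_\tau(X,Y)\cdot\tau=0$ for all $X,Y$. Let $H\subset\Or(V)$ be
its stabilizer.
\begin{enumerate}
\item $\tau$ is the torsion at a point of a Cartan--Schouten space $S$, and
$S=\Aut(S)/H$. The canonical connection of this homogeneous space has torsion
$\tau/3$ and curvature $Q_\tau$.
\item No non-zero element of $V$ or $\Lambda^2V$ is annihilated by all
$Q_\tau(X,Y)$.
\item $\Aut(S)$ is semisimple, and a maximal torus of $H$ fixes a non-zero
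vector if $V\ne0$.
\end{enumerate}
\end{lem}
\begin{proof}
The tensor $Q=Q_\tau$ is $H$-invariant and takes values in the Lie algebra
$\h$ of $H$. By \eqref{Q}, the pair $(\tau/3,Q)$ satisfies the first Bianchi
identity. It satisfies the second one as well, because
\[
\cyc\la Q(\tau(X,Y),Z)U,U'\ra=\cyc\la Q(U,U')\tau(X,Y),Z\ra
=(Q(U,U')\cdot\tau)(X,Y,Z)=0 .
\]
Nomizu's construction \cite{No} thus makes $\h\oplus V$ a Lie algebra, with
$[X,Y]=-Q(X,Y)-\frac13\tau(X,Y)$. By the second formula in \eqref{Q}, $\h$
annihilates no non-zero vector. So $\h$ is its own normalizer and generates a
closed subgroup of the simply connected group of $\h\oplus V$. The quotient
$S$ is complete and simply connected, and its canonical connection has
parallel torsion $\tau/3$ and parallel curvature $Q$. By \eqref{RD}, the
connection with torsion $\tau$ is flat. As $\Ric^g>0$, the space $S$ is a
Cartan--Schouten space. Every element of $H$ preserves $\tau$ and $Q$ and
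therefore extends to an automorphism of $S$. This proves (1).

It follows that $(V,\tau)$ is an orthogonal sum of simple ideals $V_j$, each a
compact simple Lie algebra or $\R^7$ with its cross product. Hence
$\h=\bigoplus\h_j$, where $\h_j$ is the adjoint algebra or $\g_2$. The values
of $Q$ on $V_j$ span a non-zero ideal of $\h_j$, so the values of $Q$ span
$\h$. The $V_j$ are non-trivial, absolutely irreducible and pairwise
inequivalent $\h$-modules. Thus every endomorphism commuting with $\h$ is
symmetric, and (2) follows. The compact Lie algebra $\h\oplus V$ has no
centre, and each $V_j$ has a zero weight. This gives (3).
\end{proof}

\noindent
Consider now a sequence $(M_i^n,g_i,T_i)$ of closed, connected manifolds with
\begin{equation}\label{seq}
\|\kr_i\|_\infty\le1,\qquad \diam(M_i)\le d_0 .
\end{equation}
We pass to subsequences freely and usually omit the index $i$. The symbols
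$C$ and $O(\cdot)$ refer to bounds independent of $i$ and of the point, and
$o(\cdot)$ refers to uniform convergence as $i\to\infty$.

Define a symmetric endomorphism $E$ by $\la EX,Y\ra=\la T_X,T_Y\ra$. The square
roots of its eigenvalues are the singular values of $X\mapsto T_X$. By
Proposition~\ref{basic} they are $C$-Lipschitz functions, so their oscillation
on $M$ is bounded. We group them according to their rate of growth in $i$. This
produces constants $1=\lambda_0<\lambda_1<\dots<\lambda_s$, depending on $i$,
with $\lambda_a/\lambda_{a-1}\to\infty$, and a smooth, orthogonal,
$E$-invariant splitting
\[
TM=V_0\oplus V_1\oplus\dots\oplus V_s
\]
such that, for $X\in V_a$,
\begin{equation}\label{size}
|T_X|\le C\lambda_a|X|\quad(a\ge0),\qquad
|T_X|\ge C^{-1}\lambda_a|X|\quad(a\ge1).
\end{equation}
The number $s$ and the ranks $n_a$ do not depend on $i$. Both $s=0$ and
$k:=n_0=0$ are allowed.

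Write $D=D'+B$, where $D'$ is a metric connection preserving the splitting and
$B$ is off-diagonal. For $a<b$, the $(a,b)$-block of $D_ZE$ is
$O(\lambda_b|Z|)$ by \eqref{size}, and it coincides with that of $[B_Z,E]$.
Since $E\ge C^{-1}\lambda_b^2$ on $V_b$ and $E=o(\lambda_b^2)$ on $V_a$, we
conclude that
\begin{equation}\label{B}
|B_{ab}|\ \le\ C/\max(\lambda_a,\lambda_b).
\end{equation}
In particular the $V_a$-component of $B_ZX$ is $O(|Z||X|/\lambda_a)$, whence
$B\cdot T=O(1)$. By the Gauss equation, the curvature $\kr'$ of $D'$ is the
block diagonal part of $\kr^D-B\wedge B$. Therefore
\begin{equation}\label{Dprime}
D'T=O(1),\qquad \kr'=(Q_T)_{\mathrm{diag}}+O(1).
\end{equation}
Let $T^a\in\Lambda^3V_a$ be the restriction of $T$ to $V_a$. The following
splitting principle is the central estimate of the paper. It shows that the
coupling between two scales becomes weaker as the torsion becomes larger.

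\begin{prop}\label{split}
Along a subsequence the following holds.
\begin{enumerate}
\item $|T_X-T^a_X|\le C|X|/\lambda_a$ for $X\in V_a$ and $a\ge0$.
\item For each $a\ge1$ there is a $3$-form $\tau_a$ on $\R^{n_a}$ as in
Lemma~\ref{alg} such that $T^a/\lambda_a$, written in any orthonormal frame at
any point, has distance $o(1)$ from the orbit $\Or(n_a)\tau_a$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $W_c=V_0\oplus\dots\oplus V_c$. For $c\ge1$, let $m_c$ be the component of
$T$ in
\[
(\Lambda^2W_{c-1}\otimes V_c)\oplus(W_{c-1}\otimes\Lambda^2V_c).
\]
Then $T=\sum T^a+\sum m_c$, and (1) follows once we know that
$m_c=O(1/\lambda_c)$. We prove this, together with (2), by descending
induction on $c$. Assume it for all larger indices, and put
$\lambda=\lambda_c$ and $q=\lambda^{-2}Q_{T^c}$.

Let $X,Y\in V_c$ be unit vectors. On $V_a$ with $a<c$, the diagonal block of
$Q_T(X,Y)$ is $O(\lambda\lambda_a)$ by \eqref{size}. The components of
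$T(V_c,V_c)$ outside $V_c$ are $o(\lambda)$: for the lower blocks by
\eqref{size}, and for the higher blocks by induction. So \eqref{Dprime} gives
\begin{equation}\label{Rq}
\kr'(X,Y)=\lambda^2\big(q(X,Y)+o(1)\big)\quad\text{on }W_c .
\end{equation}

Let $u$ be one of the two sections $T^c$, $m_c$ of $\Lambda^3W_c$. Then
$u=O(\lambda)$ and $\beta:=D'u=O(1)$. Consider the $\Lambda^3W_c$-valued
$2$-form $\Psi(X,Y)=q(X,Y)\cdot u$. We claim that
\begin{equation}\label{poinc}
\|\Psi\|_\infty\ \le\ o(1)\,\|u\|_\infty+C/\lambda .
\end{equation}
Let $\hat D$ be the connection that acts by $D$ on the arguments of forms and
by $D'$ on their values. By \eqref{B} and \eqref{Dprime} we have
$\hat Dq=O(1/\lambda)$, and hence $|\hat D\Psi|\le C_1$ for some constant
$C_1\geq1$. Let $\mu=\|\Psi\|_\infty$ be attained at $x$. We may assume
$\mu\ge2C_1/\lambda$. Then $|\Psi|\ge\mu/2$ on the ball $\mathcal B_1$ of radius
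$1/\lambda$ around $x$. Choose a Lipschitz function $0\le f\le1$ that equals
$1$ on $\mathcal B_1$, vanishes outside the concentric ball $\mathcal B_2$ of
radius $2/\lambda$, and satisfies $|df|\le\lambda$. We take the scalar product
of the Ricci identity
\[
\kr'(X,Y)\cdot u=(\hat D_X\beta)(Y)-(\hat D_Y\beta)(X)+\tfrac13\beta(T(X,Y))
\]
with $f\Psi$ and integrate. Only $X,Y\in V_c$ contribute, so \eqref{Rq} applies
on the left, and the last term on the right is $O(\lambda)$. The first two
terms on the right are integrated by parts. No torsion term appears in this
step, because $D$ and $\nabla^g$ define the same divergence of vector fields.
The result is
\[
\tfrac14\lambda^2\mu^2\vol(\mathcal B_1)\ \le\
\big(o(1)\lambda^2\mu\|u\|_\infty+C\lambda\mu+C\big)\vol(\mathcal B_2).
\]
By Corollary~\ref{myers} and the Bishop--Gromov inequality,
$\vol(\mathcal B_2)\le C\vol(\mathcal B_1)$. Dividing by $\lambda^2\mu$ we obtain
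\eqref{poinc}.

Take first $u=T^c$. The bounded form $\tau=T^c/\lambda$ satisfies
$D'\tau=O(1/\lambda)$, and the diameter is bounded. Along a subsequence,
$\tau$ therefore converges uniformly to a single orbit $\Or(n_c)\tau_c$. By
\eqref{poinc}, $Q_{\tau_c}\cdot\tau_c=0$. For a unit vector $X\in V_c$ we have
$T_X-T^c_X=o(\lambda)$, again by \eqref{size} and the induction hypothesis.
The lower bound in \eqref{size} now shows that $(\tau_c)_X\neq0$ for $X\ne0$.
This is (2).

Take next $u=m_c$. Since $q$ acts trivially on $W_{c-1}$,
Lemma~\ref{alg}\,(2) implies $|\Psi|\ge C^{-1}|u|$ for large $i$. So
\eqref{poinc} yields $m_c=O(1/\lambda)$.
\end{proof}

\noindent
We now enlarge each $V_a$ by the factor $\lambda_a$, that is, we pass to the
metric
\[
g'=\sum_{a=0}^s\lambda_a^2\,g|_{V_a},
\]
with norm $|\cdot|'$. By \eqref{size} and Corollary~\ref{myers}, every
$g$-minimizing geodesic satisfies
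\begin{equation}\label{length}
\int\Big(\sum_{a\ge1}\lambda_a^2|\dot\gamma_a|^2\Big)^{1/2}dt\ \le\ C,
\end{equation}
where $\dot\gamma_a$ is the $V_a$-component of the velocity. In particular,
\emph{the diameter of $g'$ remains bounded}.

Let $S_a=K_a/H_a$, with $K_a=\Aut(S_a)$, be the Cartan--Schouten space of
$\tau_a$. Put $S=\prod S_a$ and
\[
H=\Or(k)\times\prod H_a\ \subset\ G=\Or(k)\times\prod K_a\ \subset\
L=(\Or(k)\ltimes\R^k)\times\prod K_a .
\]
Thus $G/H=S$ and $L/H=\R^k\times S$. Fix an $\Ad(G)$-invariant scalar product
on $\lf=\g\oplus\R^k$ for which the two summands are orthogonal. A \emph{Cartan
connection} on a principal $H$-bundle $P\to M$ is an equivariant coframe
$\omega:TP\to\lf$ that maps the fundamental field $Z^*$ to $Z$ for all
$Z\in\h$. Its curvature $\Omega=d\omega+\frac12[\omega,\omega]$ is a horizontal
form.

\begin{prop}\label{cartan}
For large $i$ there is a Cartan connection on a principal $H$-bundle
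$P\to M$ that induces the metric $g'$ and satisfies
\[
|\Omega(X,Y)|\ \le\ o(1)\,|X|'|Y|'+C\,|X||Y|\qquad(X,Y\in TM).
\]
\end{prop}
\begin{proof}
For $a\ge1$, let $\hat\tau_a\in\Lambda^3V_a$ be obtained from $T^a/\lambda_a$
by the nearest point projection onto $\Or(n_a)\tau_a$. Near the orbit, this
projection is smooth and equivariant. Hence
$\hat\tau_a-T^a/\lambda_a=o(1)$ and $D'\hat\tau_a=O(1/\lambda_a)$. Put
$\hat\tau_0=0$. Let $P$ consist of the adapted $g$-orthonormal frames in which
each $\hat\tau_a$, $a\geq1$, equals $\tau_a$. Write $D'=D''+B'$, where $D''$ is
a connection on $P$ and $B'$ takes values in $\h^\perp$. Since
$B'\cdot\hat\tau_a=D'\hat\tau_a$, we have $B'=O(1/\lambda_a)$ on $V_a$.

Let $\omega''$ be the connection form of $D''$ and
$(\theta_0,\dots,\theta_s)$ the canonical form of $P$. Define
\[
\omega=\omega''+\sum_a\lambda_a\theta_a .
\]
In terms of the curvature $\kr''$ and the torsion $\Theta''$ of $D''$, the
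components of $\Omega(X,Y)$ in $\h$ and in $\R^{n_a}$ are, by
Lemma~\ref{alg}\,(1),
\begin{equation}\label{Om}
\kr''(X,Y)-\sum_a\lambda_a^2\,Q_{\hat\tau_a}(X,Y)\qquad\text{and}\qquad
\lambda_a\Theta''(X,Y)_a-\tfrac13\lambda_a^2\,\hat\tau_a(X,Y).
\end{equation}
Each coefficient of $Q_T$ is a linear combination of products
$T(\cdot,\cdot,e)\,T(\cdot,\cdot,e)$, where $e$ runs through an adapted
orthonormal basis. For $e\in V_a$ we have $T^a_e=O(\lambda_a)$ and
$T_e-T^a_e=O(1/\lambda_a)$. Hence $Q_T=\sum_{a\ge1}Q_{T^a}+O(1)$. The Gauss
equation and \eqref{Dprime} give
\[
\kr''=\mathrm{pr}_\h(\kr'-B'\wedge B')=\sum_{a\ge1}\mathrm{pr}_\h Q_{T^a}+O(1).
\]
Moreover, Proposition~\ref{split}\,(1) and the bounds on $B$ and $B'$ give
\[
\Theta''(X,Y)_a=\tfrac13T^a(X,Y)+O(|X||Y|/\lambda_a).
\]
Insert these two formulas in \eqref{Om}, and use $T^0=O(1)$ and
$T^a=\lambda_a(\hat\tau_a+o(1))$ for $a\ge1$.
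\end{proof}

\noindent
No derivative of $\kr$ has been estimated so far, and none is available. We
gain regularity by a heat flow for coframes, a method that goes back to
Min-Oo, Ruh and Ghanaat \cite{MR2}, \cite{GMR}. Let $E_j$ be an orthonormal
basis of $\lf$ and $e_j=\omega^{-1}(E_j)$. We regard $\Omega$ as a function with
values in $\Lambda^2\lf^*\otimes\lf$, and write $e^m\Omega$ for the collection
of its derivatives $e_{j_1}\cdots e_{j_m}\Omega$.

\begin{lem}\label{smooth}
Let $\omega$ be a Cartan connection over a closed manifold with
$|\Omega|\le\kappa\le\kappa_0$. Then the same bundle carries a Cartan connection
$\tilde\omega$ with $|\tilde\omega-\omega|\le\kappa/(2\kappa_0)$ and
$|\tilde e^m\tilde\Omega|\le C_m\kappa$ for all $m\ge0$. The constants $C_m$
depend only on $m$, $\kappa_0$ and $\lf$.
\end{lem}
\begin{proof}
Put $c_{jl}=c(E_j,E_l)=d\omega(e_j,e_l)$, so that $c-\Omega$ is constant, and
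consider
\[
(\partial_t\omega)(e_j)=\sum_le_l(c_{lj}).
\]
The linearization of the right side has the symbol of $-d^*d$. Following
DeTurck, add the Lie derivative $\mathcal L_W\omega$, where
$\omega(W)=\sum_l(\nabla^0_{e_l}\omega)(e_l)$ for a fixed $H$-invariant
connection $\nabla^0$ on $TP$. This contributes the symbol of $-dd^*$ and makes
the system strictly parabolic. Its solution is equivariant by uniqueness.
Undoing the flow of $W$, we obtain an equivariant short time solution of the
original equation.

Let $\Delta=\sum e_l^2$. For $Z\in\h$ put $f=\omega(Z^*)-Z$. Equivariance gives
$c(Z+f,E_l)=-[Z,E_l]-e_lf$, and consequently
$\partial_tf=\Delta f-\sum_lc(E_l,e_lf)$. So $f$ remains zero and $\omega$
remains a Cartan connection.

Let $*$ denote bilinear expressions with constant coefficients. The identity
$dd\omega=0$ reads $e_jc_{lp}-e_pc_{lj}=e_lc_{jp}+c*c$. Using also
$[e_j,e_l]=c*e$ and $\partial_te_j=e\Omega*e$, we find
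$\partial_t\Omega=\Delta\Omega+c*e\Omega$. By induction,
\[
(\partial_t-\Delta)\,e^m\Omega=\sum_{j=0}^me^jc*e^{m+1-j}\Omega .
\]
As long as $|\Omega|\le2\kappa_0$, it follows that
\[
(\partial_t-\Delta)|\Omega|^2\le-|e\Omega|^2+C|\Omega|^2,\qquad
(\partial_t-\Delta)|e\Omega|^2\le-|e^2\Omega|^2+C|e\Omega|^2+C|e\Omega|^3 .
\]
Thus $F=t|e\Omega|^2+2|\Omega|^2$ satisfies $(\partial_t-\Delta)F\le CF$ while
$F\le4\kappa^2$ and $t\le t_0$, where $t_0=t_0(\kappa_0,\lf)$ is small. By the
maximum principle, $F\le4\kappa^2$ up to time $t_0$. The same principle, applied
inductively to $\sum_{j\le m}a_jt^j|e^j\Omega|^2$ with
$a_0\gg a_1\gg\dots\gg a_m$, gives $|e^m\Omega|\le C_m\kappa\,t^{-m/2}$. These
bounds allow the solution to be continued up to $t_0$. Since
$|\partial_t\omega|\le C\kappa\,t^{-1/2}$, we may take
$\tilde\omega=\omega(t_0)$ after decreasing $t_0$.
\end{proof}

\begin{thm}\label{bounded}
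For every $n$ and $\Lambda>0$ there is a constant $C$ with the following
property. Let $(M^n,g)$ be closed and connected, and let $\nabla$ be a metric
connection with antisymmetric torsion $T$ such that
$\|\kr\|_\infty\diam(M)^2\le\Lambda$. Then:
\begin{enumerate}
\item $M$ admits a Riemannian metric with $|\mathrm{sec}|\cdot\diam^2\le C$.
\item $\|T\|_\infty^3\vol(M)\le C\diam(M)^{n-3}$.
\item If $\chi(M)\ne0$, then $\|T\|_\infty\diam(M)\le C$.
\end{enumerate}
\end{thm}
\begin{proof}
Normalize the diameter to $\sqrt\Lambda$. It suffices to prove uniform bounds
along a subsequence of any sequence \eqref{seq}. The Cartan connections of
Proposition~\ref{cartan} have bounded curvature, since $|\cdot|\le|\cdot|'$.
Lemma~\ref{smooth} turns them into metrics $\tilde g$ on $M$, uniformly
equivalent to $g'$, together with metric connections whose curvature, torsion
and covariant derivative of the torsion are bounded. So $\tilde g$ has bounded
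sectional curvature, and it has bounded diameter by \eqref{length}. This
proves (1).

It follows that $\vol(M,g')=\prod\lambda_a^{n_a}\vol(M,g)$ is bounded. We have
$\|T\|_\infty\le C\lambda_s$, and $n_s\ge3$ if $s\ge1$, so (2) holds. If
$s\ge1$, pass to a finite covering on which the structure group reduces to the
identity component of $H$. There the real Euler class of $V_s$ vanishes by
Lemma~\ref{alg}\,(3), and hence $\chi(M)=0$. This proves (3).
\end{proof}

\noindent
The product of a small $S^3$ with a fixed flat torus shows that the exponent
$3$ in (2) cannot be increased. Petrunin and Tuschmann \cite{PT} proved that a
bound on $|\mathrm{sec}|\cdot\diam^2$ leaves only finitely many diffeomorphism
types of closed, simply connected $n$-manifolds with finite $\pi_2$; see also
\cite{FR}. By (1), their theorem extends to connections with torsion.

\begin{cor}
Given $n$ and $\Lambda$, only finitely many diffeomorphism types of closed,
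simply connected $n$-manifolds with finite $\pi_2$ admit a metric connection
with antisymmetric torsion and $\|\kr\|_\infty\diam^2\le\Lambda$.
\end{cor}

\section{The case of small curvature}\noindent
Let $(M_i^n,g_i,T_i)$ be $\varepsilon_i$-flat with $\varepsilon_i\to0$. After
scaling, \eqref{seq} holds and $\diam(M_i)\to0$, so the previous section
applies. Multiplication of $\R^k$ by a number $\nu_i\ge1$ is an automorphism of
$\lf$ commuting with $\Ad(H)$. We apply it to the Cartan connection of
Proposition~\ref{cartan}. If $\nu_i\le\lambda_1$, or if $s=0$, the new curvature
is at most $\nu_i\cdot o(1)+C/\nu_i$ with respect to the new coframe. Let
$\nu_i\to\infty$ so slowly that this expression and $\nu_i\diam(M_i)$ tend to
zero. Lemma~\ref{smooth} then gives Cartan connections $\omega_i$ on
$P_i\to M_i$ with
\begin{equation}\label{small}
\|e^m\Omega_i\|_\infty\ \longrightarrow\ 0\qquad\text{for every }m\ge0 .
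\end{equation}
The metrics $\la\omega_i,\omega_i\ra$ on $P_i$ have uniform bounds on the
curvature and on each of its derivatives. Lifting $g_i$-minimizing geodesics
$D''$-horizontally and using \eqref{length}, we see that any two fibres of
$P_i$ are joined by a curve $\gamma$ with
\begin{equation}\label{curves}
\int|\omega_i(\dot\gamma)|\,dt\le C,\qquad
\int|\mathrm{pr}_{\R^k}\,\omega_i(\dot\gamma)|\,dt=o(1).
\end{equation}

Our aim is to extend the action of $H$ on $P_i$ to an action of $G$. The
injectivity radius of $P_i$ may tend to zero, so we first construct immersed
charts that contain all of $G$. Let $\mathcal U\subset L$ be the preimage of
$\{|x|\le1\}\times S\subset L/H$. Denote by $o$ the base point of $L/H$ and by
$\omega_L$ the left Maurer--Cartan form of $L$.

\begin{lem}\label{charts}
For any points $p_i\in P_i$ and large $i$ there are $H$-equivariant maps
$\psi_i:\mathcal U\to P_i$ with $\psi_i(1)=p_i$ and
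$\psi_i^*\omega_i\to\omega_L$ in $C^\infty$.
\end{lem}
\begin{proof}
A path $\gamma$ in $L$ starting at $1$ has a development $\tilde\gamma$ in
$P_i$, defined by $\tilde\gamma(0)=p_i$ and
$\omega_i(\partial_t\tilde\gamma)=\omega_L(\partial_t\gamma)$. Development
commutes with right multiplication by paths in $H$. So a path from $o$ to $x$
in $L/H$ determines an equivariant map from the fibre over $x$ to $P_i$. If
$\gamma$ depends on a parameter $r$, then
$u=\omega_i(\partial_r\tilde\gamma)-\omega_L(\partial_r\gamma)$ solves
\begin{equation}\label{var}
\partial_tu+[\omega_L(\partial_t\gamma),u]
=\Omega_i(\partial_t\tilde\gamma,\partial_r\tilde\gamma),\qquad u|_{t=0}=0 .
\end{equation}
By \eqref{small}, $u$ tends to zero with all derivatives for every fixed
compact smooth family of paths.

Choose a finite good cover $\{O_\alpha\}$ of $\mathcal U/H$ such that $o$ lies
in only one of its members. Over each $O_\alpha$ choose a smooth family of paths
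from $o$ to the points of $O_\alpha$, the path to $o$ being constant. These
families define equivariant maps $\psi_\alpha$ over $O_\alpha$, and
$\psi_\alpha^*\omega_i\to\omega_L$ by \eqref{var}.

Since $\pi_1(S)=0$, the two families over $O_\alpha\cap O_\beta$ are homotopic
with fixed end points. By \eqref{var}, a homotopy yields paths from
$\psi_\alpha(y)$ to $\psi_\beta(y)$ whose velocities tend to zero with all
derivatives in $y$. Since $\pi_2(S)=0$, the three homotopies over a triple
intersection can be filled in. By \eqref{var} once more, the triangle formed by
the three short paths is then contractible through loops of length $o(1)$.

The exponential map of $P_i$ at $\psi_\alpha(y)$ is a local diffeomorphism on a
ball of fixed radius. Lift the points $\psi_\beta(y)$ to this ball along the
short paths. By the property of triangles, the lifted configurations for
different $\alpha$ correspond under the natural local isometries between the
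balls. Their centre of mass \cite{Ka}, weighted with a fixed partition of
unity, therefore projects to a point $\psi_i(y)$ independent of $\alpha$. The
map $\psi_i$ is equivariant, and in these charts it differs from $\psi_\alpha$
by $o(1)$ in $C^\infty$.
\end{proof}

\begin{prop}\label{action}
For large $i$, the action of $H$ on $P_i$ extends to a smooth right action of
$G$. Uniformly in $g\in G$ and in unit vectors $Z\in\g$, it satisfies
\[
R_g^*\omega_i-\Ad(g^{-1})\omega_i\to0\ \text{ in }C^\infty,\qquad
\omega_i(Z^*)\to Z .
\]
\end{prop}
\begin{proof}
For an $H$-equivariant map $\varphi:G\to P_i$, consider the $1$-form
\[
\eta(\varphi)_g=\Ad(g)\,(\varphi^*\omega_i-\omega_G)_g,
\]
where $\omega_G$ is the Maurer--Cartan form of $G$. It is horizontal and
$H$-invariant, so it is an $\lf$-valued $1$-form on $S$. Fix a small number
$r>0$. We call $\varphi$ \emph{balanced} if
\[
d^*\eta(\varphi)=0\quad\text{and}\quad\|\eta(\varphi)\|_{C^{1,1/2}}\le r,
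\]
where the H\"older norm is defined by the metric of $S$. For $a\in G$, the map
$g\mapsto\varphi(ag)$ has the form $\Ad(a^{-1})\,a^*\eta(\varphi)$. It is
therefore balanced whenever $\varphi$ is.

We claim that, for large $i$, each $p\in P_i$ determines a unique balanced map
$\varphi_p$ with $\varphi_p(1)=p$. It suffices to check this along an arbitrary
sequence $p_i$, with $r$ independent of the sequence. Take the charts $\psi_i$
of Lemma~\ref{charts}, and consider the maps
\begin{equation}\label{xi}
\varphi(g)=\psi_i\big(\exp(\xi(gH))\,g\big),\qquad \xi:S\to\lf,\quad \xi(o)=0 .
\end{equation}
Then $\mathcal F_i(\xi)=d^*\eta(\varphi)$ is a smooth map from a neighbourhood
of zero in $\{\xi\in C^{2,1/2}:\xi(o)=0\}$ to the space of $\lf$-valued
$C^{0,1/2}$-functions with mean value zero. As $i\to\infty$, it converges with
all derivatives to
\[
\mathcal F(\xi)=d^*(e^{-\xi}de^{\xi}).
\]
We have $\mathcal F(0)=0$, and the derivative at $0$ is the Laplacian of $S$,
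which is an isomorphism between these spaces. By the inverse function theorem,
$\mathcal F_i$ has exactly one zero $\xi_i$ in a ball whose radius depends only
on $\mathcal F$. By elliptic regularity, $\xi_i\to0$ in $C^\infty$. This proves
existence.

For uniqueness, let $\varphi$ be balanced with $\varphi(1)=p_i$. As $S$ is
compact and simply connected, there is a number $\ell$ such that all loops at
$o$ of length at most $2\diam(S)+1$ contract through loops of length at most
$\ell$. Along paths of length at most $\ell$, the map $\varphi$ lifts through
the local diffeomorphism $\psi_i$. Indeed, by Gronwall's inequality the lift
stays within $Cr+o(1)$ of the inclusion $G\subset\mathcal U$. Hence $\varphi$
has a global equivariant lift, which is of the form \eqref{xi}. Solving the
definition of $\eta(\varphi)$ for $d\xi$ gives
$\|\xi\|_{C^{2,1/2}}\le Cr+o(1)$. For small $r$ this forces $\xi=\xi_i$.

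Now define $p\cdot g=\varphi_p(g)$. By uniqueness,
$\varphi_{p\cdot a}(g)=\varphi_p(ag)$. So we have a right action, and it extends
that of $H$. Finally, replace the condition $\xi(o)=0$ by $\xi(o)=\log y$, with
$y\in L$ near $1$. The constant $\log y$ is a zero of $\mathcal F$, and the
corresponding zeros of $\mathcal F_i$ depend smoothly on $y$ and converge to it
with all derivatives. Thus the action is smooth, and in the charts $\psi_i$ it
converges smoothly to the multiplication $(y,g)\mapsto yg$ of $L$. The two
limits follow.
\end{proof}

\noindent
Average the metric $\la\omega_i,\omega_i\ra$ over $G$. The resulting invariant
metrics $h_i$ still have uniform bounds on the curvature and on each of its
derivatives. The distance of a vector $v\in TP_i$ from the tangent space of the
orbit is at most $|\mathrm{pr}_{\R^k}\omega_i(v)|+o(1)|v|$. Hence
\eqref{curves} implies
\begin{equation}\label{point}
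\diam(P_i/G)\ \longrightarrow\ 0 .
\end{equation}
We can now apply the equivariant fibration theorem, which incorporates the
theorem of Gromov and Ruh.

\begin{thm}[{see \cite[Thm~2.6 and \S\S3--4]{CFG}}]\label{cfg}
Let $(P_i,h_i)$ be closed, connected manifolds of a fixed dimension with
uniform bounds on the curvature and on each of its derivatives. Suppose that a
compact Lie group acts on them isometrically, and that they converge in the
equivariant Gromov--Hausdorff sense to a closed Riemannian manifold $P_\infty$.
Then for large $i$ there are equivariant fibre bundles $P_i\to P_\infty$ with
the following properties.
\begin{enumerate}
\item The fibres are connected, their second fundamental forms are uniformly
bounded, and their intrinsic diameters tend to zero.
\item The fibres are infranilmanifolds, covered by nilmanifolds with bounded
degree, and the group preserves their affine structures.
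\item There are invariant metrics $h_i'$, with $h_i'-h_i\to0$ in $C^2$, which
induce left invariant metrics on the fibres.
\end{enumerate}
\end{thm}

\noindent
The manifolds that we shall obtain are the following ones.

\begin{dfn}\label{model}
Let $N=\Gamma\backslash\tilde N$ be a compact nilmanifold with a left invariant
metric, and let $S$ be a Cartan--Schouten space. Let a compact Lie group $A$ act
on $N$ by affine isometries with finite stabilizers, and on $S$ through a
homomorphism $\rho:A\to\Aut(S)$, so that the action on $N\times S$ is free. We
call $(N\times S)/A$ a \emph{$\delta$-model} if
\[
|[X,Y]|\le|X||Y|,\qquad |\rho_*Z|\le|Z^*|,\qquad \diam(N/A)\le\delta
\]
for all $X,Y$ in the Lie algebra of $\tilde N$ and all $Z$ in the Lie algebra
$\af$ of $A$. Here $Z^*$ is the fundamental field on $N$, and $\rho_*Z$ is
measured with the Killing form.
\end{dfn}

\noindent
The identity component $A^0$ is automatically a torus acting on $N$ by central
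translations. Indeed, its elements lift to affine maps of $\tilde N$ commuting
with $\Gamma$, and these are right translations. A right translation by $x$ is
isometric only if the unipotent map $\Ad(x)$ is orthogonal, that is, only if
$x$ is central.

\begin{thm}\label{main}
For every $n$ and $\delta>0$ there are $\varepsilon>0$ and $w<\infty$ with the
following property. If a closed, connected Riemannian manifold $M^n$ carries a
metric connection with antisymmetric torsion such that
\[
\|\kr\|_\infty\cdot\diam(M)^2\le\varepsilon,
\]
then $M$ is diffeomorphic to a $\delta$-model $(N\times S)/A$ in which $A$ has
at most $w$ components.
\end{thm}
\begin{proof}
Otherwise there are $\varepsilon_i$-flat manifolds $M_i$, with
$\varepsilon_i\to0$, for which the conclusion fails with $w=i$. Construct
$(P_i,h_i)$ as above. Let $P_i^0$ be a component of $P_i$ and $G'\subset G$ its
stabilizer. This is an open subgroup, which we may assume independent of $i$.
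The orbit maps are uniformly Lipschitz, and $\diam(P_i^0)$ is bounded by
\eqref{point}. So a subsequence of $P_i^0$ converges equivariantly to a compact
$G'$-space $P_\infty$, on which $G'$ is transitive by \eqref{point}. Under our
curvature bounds, the limit is the quotient of a smooth Riemannian manifold by
a compact group of isometries \cite{Fu}. It therefore has an open subset that
is a smooth Riemannian manifold. Being homogeneous, $P_\infty$ is itself such a
manifold, and Theorem~\ref{cfg} applies.

Let $A\subset G'$ be the stabilizer of a point of $P_\infty$, and let $N_i$ be
the fibre over that point. The map $(x,g)\mapsto x\cdot g$ identifies
$(N_i\times G)/A$ with $P_i$, where $a(x,g)=(x\cdot a^{-1},ag)$. Dividing by $H$
we obtain
\[
M_i=P_i/H=(N_i\times S)/A .
\]
Here $A$ acts on $S$ through the projection
$\rho:G\to\prod K_a\subset\Aut(S)$. The action on $N_i\times S$ is free, because
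$H$ acts freely on $P_i$.

Give $N_i$ the metric induced by $h_i'$. Then $A$ acts by affine isometries.
Proposition~\ref{action} gives $|Z^*|\ge|Z|/2$ for $Z\in\af$, so the stabilizers
are finite and $|\rho_*Z|\le C|Z^*|$. By the Gauss equation, the curvature of
$N_i$ is bounded. The scalar curvature of a left invariant metric on a
nilpotent group is $-\frac14\sum|[X_j,X_l]|^2$, for an orthonormal basis $X_j$.
Hence the Lie bracket is bounded as well.

Replace $N_i$ by its canonical nilmanifold covering, which has bounded degree.
Replace $A$ by the group of pairs consisting of an element of $A$ and a lift of
its action. The quotient $(N_i\times S)/A$ does not change, the number of
components of the group stays bounded, and still $\diam(N_i)\to0$. After
multiplying the metric by a large constant independent of $i$, we have
exhibited $M_i$ as a $\delta$-model for large $i$. This is a contradiction.
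\end{proof}

\begin{cor}
There are $\varepsilon(n)>0$ and $w(n)$ such that every closed, connected,
$\varepsilon(n)$-flat manifold $M^n$ has the following properties.
\begin{enumerate}
\item A covering of degree at most $w(n)$ is a bundle over a nilmanifold whose
structure group is a torus and whose fibre is the quotient of a
Cartan--Schouten space $S$ by a finite abelian group.
\item The universal covering of $M$ is diffeomorphic to $\R^k\times S$.
\item If $\pi_1(M)$ is finite, then $M$ admits a flat metric connection with
antisymmetric torsion. If $M$ is simply connected, it is diffeomorphic to a
product of compact simple Lie groups and $7$-spheres.
\item If $\pi_3(M)$ and $\pi_7(M)$ are finite, then $M$ is an
infranilmanifold.
\end{enumerate}
\end{cor}
\begin{proof}
Take $\delta=1$. The covering $(N\times S)/A^0$ fibres over the nilmanifold
$N/A^0$. Its fibre is the quotient of $S$ by the finite kernel of the action of
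$A^0$ on $N$. This proves (1), and (2) follows by pulling the bundle back to the
contractible universal covering of the base. If $\pi_1(M)$ is finite, the base
is a point, and $M$ is the quotient of $S$ by the stabilizer of a point of $N$.
Under the assumption of (4), $S$ is a point, and $M$ is the quotient of $N/A^0$
by a finite group acting freely and affinely.
\end{proof}

\section{A family of almost flat connections}
\subsection{Construction}
Let $M^n=(N\times S)/A$ be a $\delta$-model. Scale every irreducible factor of
$S$ to diameter one. The group $A$ still acts by automorphisms, and only
finitely many spaces $S$ of dimension at most $n$ remain. All constants below
therefore depend on $n$ only.

The orthogonal complements of the $A$-orbits in $N$ and the tangent spaces of
$S$ define a splitting $TM=\mathcal H\oplus\mathcal V$. For $0<r\le1$, the
metric and the $3$-form
\[
g_r=g_N|_{\mathcal H}+r^2g_S,\qquad T_r=r^2\,T_S\in\Lambda^3\mathcal V^*
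\]
are well defined on $M$, and $\diam(M,g_r)\le\delta+Cr$. We estimate the
curvature of the corresponding connection $\nabla$. Locally, $M$ is the bundle
with fibre $S$ associated with the principal bundle
$\tilde N\to\tilde N/\exp\af$, and $\mathcal H$ comes from the principal
connection $\af^\perp$. Its curvature $F$ is, up to sign, the $\af$-component of
the Lie bracket. By Definition~\ref{model}, the curvature of the base, the form
$\rho_*F$ and its covariant derivative are bounded.

We compare $\nabla$ with an auxiliary metric connection $\nabla^0$. On
$\mathcal H$, let $\nabla^0$ be the pull-back of the Levi-Civita connection of
the base. On $\mathcal V$, let it be the flat connection $\nabla^S$ in the
directions of the fibre, and put $\nabla^0_XU=[X,U]$ for a horizontal lift $X$.
The torsion of $\nabla^0$ is $\Theta^0=T_r+\Phi$. Here $\Phi$ vanishes if one
argument is vertical, and for horizontal lifts
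$\Phi(X,Y)=-[X,Y]^{\mathcal V}$ is the Killing field $\xi$ of $\pm\rho_*F(X,Y)$
on the fibre. With respect to $g_r$,
\[
|\Theta^0|\le C/r,\qquad|\Phi|\le Cr,\qquad|\nabla^0\Phi|\le C .
\]
On $\mathcal H$, the curvature $\kr^0$ is that of the base. Horizontal transport
preserves the flat connection $\nabla^S$, so on $\mathcal V$ the only component
is $\kr^0(X,Y)=\nabla^S_\xi-\mathcal L_\xi$. The norm of this endomorphism does
not depend on $r$. Hence $|\kr^0|\le C$.

The torsions of the two metric connections differ by $\Phi$. So
$\Xi=\nabla-\nabla^0$ is a universal linear expression in $\Phi$, and every term
in
\[
\kr(X,Y)=\kr^0(X,Y)+(\nabla^0_X\Xi)_Y-(\nabla^0_Y\Xi)_X
+\Xi_{\Theta^0(X,Y)}+[\Xi_X,\Xi_Y]
\]
is bounded independently of $r$. Taking $r\le\delta$ and recalling
Theorem~\ref{main}, we have proved the following.

\begin{thm}\label{iff}
Every $n$-dimensional $\delta$-model carries a $C(n)\delta^2$-flat metric
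connection with antisymmetric torsion. Consequently, a closed, connected
manifold admits $\varepsilon$-flat connections of this type for every
$\varepsilon>0$ if and only if it is diffeomorphic to a $\delta$-model for every
$\delta>0$.
\end{thm}

\noindent
We do not claim that an $\varepsilon(n)$-flat manifold is $\varepsilon$-flat for
all $\varepsilon$, as is the case for $T=0$.

\subsection{An example with non-trivial Pontryagin class}
If $A$ is finite, the flat connections of $N$ and $S$ descend to
$(N\times S)/A$, and all rational Pontryagin classes vanish. We show that this
can fail when $A$ is a circle.

Embed $\Z[\sqrt2]^4$ as a lattice in $\R^4\times\R^4$ by $x\mapsto(x,\bar x)$,
where the bar is Galois conjugation, and let $\mathbb T^8$ be the quotient
torus. Denote the coordinates on the two factors by $x$ and $y$, and their
standard symplectic forms by $\sigma_+$ and $\sigma_-$. On lattice vectors these
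forms take conjugate values in $\Z[\sqrt2]$. Hence
\[
f_1=\sigma_++\sigma_-,\qquad f_2=\sqrt2\,(\sigma_+-\sigma_-)
\]
are integral. Let $N\to\mathbb T^8$ be the principal $\R^2/\Z^2$-bundle with
connection forms $\alpha_1,\alpha_2$ such that $d\alpha_j=f_j$. It is a
$2$-step nilmanifold. Let $A$ be the second circle of the structure group. We
let it act on $S=S^3\subset\mathbb C\oplus\R^2$ by rotation of $\mathbb C$, which
preserves the metric and the torsion of $S^3=\mathrm{SU}(2)$. Put
\[
M^{12}=(N\times S^3)/A .
\]

For $t=(1+\sqrt2)^j$, $j\geq1$, consider the left invariant metric
\[
h_t=|dx|^2+t^{-4}|dy|^2+t^{-8}\alpha_1^2+(\alpha_2+\sqrt2\,\alpha_1)^2
\]
on $N$. Its structure constants are bounded independently of $t$, because
\[
d(t^{-4}\alpha_1)=t^{-4}\sigma_++t^{-4}\sigma_-,\qquad
d(\alpha_2+\sqrt2\,\alpha_1)=2\sqrt2\,\sigma_+ .
\]
The generator of $A$ has length one. Since $t$ is a unit of $\Z[\sqrt2]$ with
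$|\bar t|=1/t$, the map $(x,y)\mapsto(tx,\bar ty)$ is a diffeomorphism of
$\mathbb T^8$. It pulls back $t^{-2}(|dx|^2+|dy|^2)$ to $|dx|^2+t^{-4}|dy|^2$.
Therefore $\diam(N/A)=O(1/t)$. After multiplying $h_t$ by a fixed constant, we
see that $M^{12}$ is a $\delta$-model for every $\delta>0$.

On the other hand, $M^{12}$ is the sphere bundle of $\zeta\oplus\R^2$ over the
parallelizable manifold $N/A$, where $\zeta$ is a complex line bundle with real
Chern class $[f_2]$. So $p_1(M^{12})$ is the pull-back of $[f_2]^2$. The
pull-back is injective, as the sphere bundle has a section. On $N/A$ the form
$f_1$ is exact, whence $[f_2]^2=8[\sigma_+^2]$. By the Gysin sequence, this
class vanishes only if $\sigma_+^2=f_1\wedge\beta$ for a constant $2$-form
$\beta$ on $\mathbb T^8$. But the form
$\vartheta=\sigma_+^2-\sigma_+\wedge\sigma_-+\sigma_-^2$ satisfies
\[
\vartheta\wedge f_1=\sigma_+^3+\sigma_-^3=0,\qquad
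\vartheta\wedge\sigma_+^2=\sigma_+^2\wedge\sigma_-^2\ne0 ,
\]
so no such $\beta$ exists. Real cohomology injects under finite coverings, and
we arrive at the following result.

\begin{thm}\label{example}
The closed manifold $M^{12}$ admits $\varepsilon$-flat metric connections with
antisymmetric torsion for every $\varepsilon>0$, and its first rational
Pontryagin class is non-zero. In particular, no finite covering of $M^{12}$
admits a flat linear connection, and the group $A$ in Theorem~\ref{main} cannot
in general be chosen finite.
\end{thm}

\begin{thebibliography}{WYZ}
\bibitem[Ag]{Ag} I.~Agricola, \emph{The Srn\'\i\ lectures on non-integrable
geometries with torsion}, Arch. Math. (Brno) 42 (2006), suppl., 5--84.
\bibitem[AF]{AF} I.~Agricola, Th.~Friedrich, \emph{A note on flat metric
connections with antisymmetric torsion}, Differential Geom. Appl. 28 (2010),
480--487; arXiv:0911.1602.
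\bibitem[CS]{CS} \'E.~Cartan, J.\,A.~Schouten, \emph{On Riemannian geometries
admitting an absolute parallelism}, Proc. Akad. Wetensch. Amsterdam 29 (1926),
933--946.
\bibitem[CFG]{CFG} J.~Cheeger, K.~Fukaya, M.~Gromov, \emph{Nilpotent structures
and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992),
327--372.
\bibitem[CMS]{CMS} R.~Cleyton, A.~Moroianu, U.~Semmelmann, \emph{Metric
connections with parallel skew-symmetric torsion}, Adv. Math. 378 (2021);
arXiv:1807.00191.
\bibitem[FR]{FR} F.~Fang, X.~Rong, \emph{The second twisted Betti number and
the convergence of collapsing Riemannian manifolds}, Invent. Math. 150 (2002),
61--109.
\bibitem[Fu]{Fu} K.~Fukaya, \emph{A boundary of the set of the Riemannian
manifolds with bounded curvatures and diameters}, J. Differential Geom. 28
(1988), 1--21.
\bibitem[Gh]{Gh} P.~Ghanaat, \emph{Geometric construction of holonomy coverings
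for almost flat manifolds}, J. Differential Geom. 34 (1991), 571--580.
\bibitem[GMR]{GMR} P.~Ghanaat, M.~Min-Oo, E.\,A.~Ruh, \emph{Local structure of
Riemannian manifolds}, Indiana Univ. Math. J. 39 (1990), 1305--1312.
\bibitem[Gr]{Gr} M.~Gromov, \emph{Almost flat manifolds}, J. Differential Geom.
13 (1978), 231--241.
\bibitem[KPT]{KPT} V.~Kapovitch, A.~Petrunin, W.~Tuschmann, \emph{Nilpotency,
almost nonnegative curvature, and the gradient flow on Alexandrov spaces}, Ann.
of Math. 171 (2010), 343--373.
\bibitem[Ka]{Ka} H.~Karcher, \emph{Riemannian center of mass and mollifier
smoothing}, Comm. Pure Appl. Math. 30 (1977), 509--541.
\bibitem[MR1]{MR1} M.~Min-Oo, E.\,A.~Ruh, \emph{Comparison theorems for compact
symmetric spaces}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 335--353.
\bibitem[MR2]{MR2} M.~Min-Oo, E.\,A.~Ruh, \emph{Curvature deformations}, in:
Curvature and topology of Riemannian manifolds, Lecture Notes in Math. 1201,
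Springer, 1986, 180--190.
\bibitem[MS]{MS} A.~Moroianu, P.~Schwahn, \emph{Geometries with parallel,
skew-symmetric and closed torsion}, arXiv:2605.13227.
\bibitem[No]{No} K.~Nomizu, \emph{Invariant affine connections on homogeneous
spaces}, Amer. J. Math. 76 (1954), 33--65.
\bibitem[PT]{PT} A.~Petrunin, W.~Tuschmann, \emph{Diffeomorphism finiteness,
positive pinching, and second homotopy}, Geom. Funct. Anal. 9 (1999), 736--774.
\bibitem[Ru]{Ru} E.\,A.~Ruh, \emph{Almost flat manifolds}, J. Differential
Geom. 17 (1982), 1--14.
\bibitem[WYZ]{WYZ} Q.~Wang, B.~Yang, F.~Zheng, \emph{On Bismut flat manifolds},
Trans. Amer. Math. Soc. 373 (2020), 5747--5772.
\bibitem[Wo]{Wo} J.\,A.~Wolf, \emph{On the geometry and classification of
absolute parallelisms I, II}, J. Differential Geom. 6 (1972), 317--342, and 7
(1972), 19--44.
\end{thebibliography}
\end{document}
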